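\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,xspace,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\TW}{\textsc{Treewidth}\xspace}
\newcommand{\PW}{\textsc{Pathwidth}\xspace}
\newcommand{\FSAT}{\textsc{Formula Satisfiability}\xspace}

\title{An approximate polynomial Turing kernel for Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \TW problem asks whether a graph has a tree decomposition of width at most $k$. It is fixed-parameter tractable but is not expected to have a polynomial kernel. Lokshtanov et al.\ (STOC '17) asked whether it has at least a polynomial Turing kernel with a constant approximation ratio.

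We show that it does. Given an oracle that approximates treewidth within a factor $c$ on graphs of size polynomial in $k$, we decompose any graph of treewidth $k$ with width at most $2ck+1$ in expected polynomial time. First, we use representative sets in gammoids to compute, for any set $T$ of terminals, a \emph{minor} with $\Oh(|T|^9)$ edges that preserves all three-way vertex cuts of $T$. For two-way cuts $\Oh(|T|^4)$ edges suffice, which answers a question of Chekuri and Chuzhoy (SODA '15). Second, we use these minors to shrink the bags of a decomposition. Finally, we show that exact \TW and \PW are WK[1]-hard. Under the conjecture of Hermelin et al.\ some loss in the ratio is therefore unavoidable.
\end{abstract}

\section{Introduction}

In the \TW problem we are given a graph $G$ and an integer $k$ and must decide whether $\tw(G)\le k$. Bodlaender~\cite{Bod96} showed that this takes linear time for fixed $k$, and Korhonen and Lokshtanov~\cite{KL23} brought the dependence on $k$ down to $2^{\Oh(k^2)}$. In time $2^{\Oh(k)}n$ one can find a decomposition of width $2k+1$~\cite{Kor21}, and in polynomial time one of width $\Oh(k\sqrt{\log k})$~\cite{FHL08}. A constant ratio in polynomial time is ruled out under the Small Set Expansion Hypothesis~\cite{WAPL14}.

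Since the treewidth of a disjoint union is the maximum over its parts, \TW has no polynomial kernel unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$~\cite{BDFH09,Dru15}. This argument does not apply to \emph{Turing kernels}, which may pose many small queries and can treat each part separately. Lokshtanov, Panolan, Ramanujan, and Saurabh~\cite{LPRS17} asked whether \TW has a polynomial kernel with a constant approximation ratio, and singled out the Turing version of this question. Approximate Turing kernels were formalized by Hols, Kratsch, and Pieterse~\cite{HKP20}. In their model the oracle is itself only $c$-approximate, and the output must be within a factor $\alpha c$ of the optimum.

The usual constant-factor algorithms repeatedly ask for a balanced separator of a small vertex set $T$. The cut-covering lemma of Kratsch and Wahlstr\"om~\cite{KW20} reduces this task to a graph with $\Oh(|T|^3)$ vertices, so that an exact oracle for any NP-hard problem could solve it. However, the reduction turns neighborhoods into cliques and may increase the treewidth, so the answer of an approximate treewidth oracle on the reduced graph is not bounded in terms of $\tw(G)$. A minor of $G$ would not have this defect. Chekuri and Chuzhoy~\cite{CC15} posed the computation of small vertex-cut sparsifiers that are minors as an open problem. They found minors of size $\Oh(|T|^4)$ that preserve two prescribed linkages, and used them to preserve treewidth up to a polylogarithmic factor. The corresponding question for two connectivities in a matroid was studied by Chen and Whittle~\cite{CW14}.

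\subparagraph{Our work.}
We give a randomized approximate Turing kernel for \TW whose queries have $\Oh(k^9\log^{9/2}k)$ edges and whose output has width at most $2ck+1$, where $k=\tw(G)$. We also show that an exact polynomial Turing kernel is unlikely. To our knowledge neither statement was known. The proofs fall into three parts.

In the first part (Section~\ref{sec:minor}) we compute a minor with $\Oh(|T|^{s^2})$ edges that preserves all $s$-way vertex cuts of $T$, for any fixed $s$. The starting point is the method that Hols and Kratsch~\cite{HK18}, building on~\cite{KW20}, used for \textsc{Subset Feedback Vertex Set}. A replacement argument shows that a solution which cannot be improved has a path packing from the terminals. This packing is read as independence in a gammoid, and a representative set then tells us what no such solution uses. They remove the unused vertices by a torso operation. We must instead choose, for some edge, between deletion and contraction. We use one representative-set test for each operation. Neither test alone need ever succeed, as a long path shows for deletion. The main new step is that, if both tests fail for an edge, the \emph{resultant} of the two certificates distinguishes this edge from all others. This can happen for only polynomially many edges.

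In the second part (Section~\ref{sec:bags}) we apply this to a largest bag of the current decomposition. The oracle's decomposition of the minor yields a balanced separator, which we carry back to $G$ and use in the local improvement step of Korhonen~\cite{Kor21}.

In the third part (Section~\ref{sec:hard}) we reduce satisfiability of formulas with $n$ variables and arbitrary length to \TW and \PW with $k\in\Oh(n^6)$. Both problems are thus hard for every level of the hierarchy of Hermelin et al.~\cite{HKSWW15}, who conjecture that already hardness for WK[1] excludes a polynomial Turing kernel.

\section{Preliminaries}

Graphs are simple, and parallel edges created by a contraction are merged. A \emph{tree decomposition} of $G$ is a tree with a \emph{bag} $B_t\subseteq V(G)$ at each node $t$, such that every edge lies in a bag and the nodes containing any given vertex form a nonempty subtree. Its width is the largest bag size minus one. In a \emph{path decomposition} the tree is a path. The \emph{adhesion} of a tree edge is the intersection of its two bags.

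We use the following standard facts. Treewidth does not increase under taking minors. Every clique lies in a bag. A connected subgraph that meets the bags of two nodes meets all bags and adhesions on the path between them. For every $W\subseteq V(G)$ there is a bag $X$ such that each component of $G-X$ has at most $|W|/2$ vertices of $W$. By contracting tree edges one can make a decomposition \emph{reduced}, meaning that no bag is contained in an adjacent one; it then has at most $|V(G)|$ nodes.

\subparagraph{Parameterized complexity.}
A \emph{polynomial Turing kernel} is a polynomial-time algorithm that decides an instance with parameter $k$ using an oracle for instances of size $k^{\Oh(1)}$. It is \emph{$\alpha$-approximate}~\cite{HKP20} if, given a $c$-approximate oracle instead, it returns an $\alpha c$-approximate solution.

A \emph{polynomial parameter transformation} is a polynomial-time reduction that bounds the new parameter by a polynomial in the old one. Among NP-complete problems such reductions transfer polynomial Turing kernels. Hermelin et al.~\cite{HKSWW15} define classes
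\[
\mathrm{MK}[1]\subseteq\mathrm{WK}[1]\subseteq\mathrm{MK}[2]\subseteq\mathrm{WK}[2]\subseteq\cdots.
\]
Every problem in $\mathrm{MK}[t]$ has a polynomial parameter transformation to satisfiability of formulas of bounded depth, parameterized by the number of variables. They conjecture that no WK[1]-hard problem has a polynomial Turing kernel.

\subparagraph{Gammoids and representative sets.}
A vertex set $S$ is \emph{linked} to a vertex set $T$ if there are $|S|$ vertex-disjoint paths from $T$ to $S$, where paths of length zero are allowed. The sets linked to $T$ are the independent sets of a linear matroid, the \emph{gammoid} with sources $T$. We use representative sets~\cite{Lov77,Mar09} in the following form, which corresponds to a direct sum of $s$ copies of a matroid (cf.~\cite{KW20,HK18}). Here $u^{\otimes s}$ is the $s$-th tensor power of a vector $u$, and a \emph{form} is a homogeneous polynomial.

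\begin{lemma}\label{lem:rep}
Let $u$ and $w_f$, for $f\in F$, be vectors in $\Q^T$.
\begin{enumerate}
\item Suppose that $u^{\otimes s}$ is in the span of the $w_f^{\otimes s}$. If $y_1,\dots,y_s\in\Q^T$ satisfy $u\cdot y_i\ne0$ for all $i$, then some $f\in F$ satisfies $w_f\cdot y_i\neq0$ for all $i$.
\item Otherwise there is a form $\varphi$ of degree $s$ with $\varphi(u)\ne0$ and $\varphi(w_f)=0$ for all $f\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, apply the linear functional $y_1\otimes\dots\otimes y_s$, which maps $w^{\otimes s}$ to $\prod_i w\cdot y_i$. For the second, take a linear functional $\ell$ that vanishes on the span but not on $u^{\otimes s}$, and put $\varphi(w)=\ell(w^{\otimes s})$.
\end{proof}

\section{Randomized reduction to a small minor}\label{sec:minor}

Fix an integer $s\ge2$. Let $G=(V,E)$ be a graph and $T\subseteq V$ a nonempty set of \emph{terminals}.

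\begin{definition}
A \emph{split} of a graph is a partition $(X,A_1,\dots,A_s)$ of its vertices into possibly empty sets, with no edge between $A_i$ and $A_j$ for $i\ne j$. Its \emph{separator} is $X$ and its \emph{order} is $|X|$. A split $(X',A_1',\dots,A_s')$, possibly of another graph containing $T$, \emph{dominates} it if $|X'|\le|X|$ and $T\cap A_i'\subseteq T\cap A_i$ for all $i$.
\end{definition}

Domination is transitive. In a minor of $G$, we identify each terminal with the branch set that contains it.

\begin{theorem}\label{thm:minor}
In randomized polynomial time one can compute a minor $H$ of $G$ in which the terminals are distinct vertices, no non-terminal is isolated, and
\[
|E(H)|\le\binom{|T|+s^2-1}{s^2}.
\]
There is a polynomial-time procedure that, given a split of $H$, returns a split of $G$ dominating it or reports failure. With probability at least $1-2^{-|V|}$ it fails on no split.
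\end{theorem}

We proceed in four steps. We first show that a split can be improved unless it has certain path packings. Then we choose a matrix that turns these packings into solutions of linear systems. Next we derive a test for deleting and a test for contracting an edge, and prove that almost every edge passes one of them. Finally we apply the tests exhaustively.

\subparagraph{Analyzing splits.}
Let $G'$ be the graph obtained by subdividing every edge of $G$ once. We take $V'=V\cup E$ as its vertex set, so an edge of $G$ is also a vertex of $G'$. A split $(S,A_1,\dots,A_s)$ of $G'$ is \emph{tight} if, for every $i$, the set $S$ is linked to $T\setminus A_i$ in $G'-A_i$. Tight splits take the place of the dominant solutions of~\cite{HK18}. Tightness can be tested by $s$ flow computations.

\begin{lemma}\label{lem:replace}
Given a split $(S,A_1,\dots,A_s)$ of $G'$ that is not tight, we can compute in polynomial time a split of $G$ of order less than $|S|$ that dominates it.
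\end{lemma}

\begin{proof}
By Menger's Theorem there are an index $i$ and a set $Y\subseteq V'\setminus A_i$ with $|Y|<|S|$ that meets all paths from $T\setminus A_i$ to $S$ in $G'-A_i$. Let $R$ be the set of vertices reachable from $T\setminus(A_i\cup Y)$ in $G'-A_i-Y$. It avoids $S\cup A_i$, so it has no neighbor in $A_i$, and hence all its neighbors outside $R$ lie in $Y$. Put $A_j'=R\cap A_j$ for $j\neq i$ and $A_i'=V'\setminus(R\cup Y)$. Then $(Y,A_1',\dots,A_s')$ is a split of $G'$. It dominates the given one because $T\setminus A_i\subseteq R\cup Y$.

For each $f\in Y\cap E$ move one end of $f$ into the separator, and then restrict all sets to $V$. An edge of $G$ whose ends were in different parts must belong to $Y$. We therefore obtain a split of $G$ of order at most $|Y|$, and it is still dominating.
\end{proof}

\subparagraph{Setting up the gammoid.}
Consider symmetric rational matrices $M$ indexed by $V'$ in which $M[a,b]=0$ unless $a=b$ or $ab$ is an edge of $G'$. We call $M$ \emph{generic} if the following hold.
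\begin{description}
\item[(G1)] $M$ has an inverse $\Gamma$, and for every $e\in E$ the numbers $M[e,e]$, $\Gamma[e,e]$, and $1-M[e,e]\Gamma[e,e]$ are nonzero.
\item[(G2)] If $A,S\subseteq V'$ are disjoint and $S$ is linked to $T\setminus A$ in $G'-A$, then the submatrix of $M$ with rows $V'\setminus(A\cup T)$ and columns $V'\setminus(A\cup S)$ has full row rank.
\end{description}
This is a symmetric variant of the classical representation of gammoids~\cite{IP73}; see also~\cite{STD10}.

\begin{lemma}\label{lem:generic}
Let $n\ge\max\{2,|V|\}$. If the free entries of $M$ are drawn independently and uniformly from $\{1,\dots,2^{5n^2}\}$, then $M$ is generic with probability at least $1-2^{-n}/n^2$.
\end{lemma}

\begin{proof}
We show that each condition follows from the non-vanishing of a nonzero polynomial in the free entries. The determinant of $M$, its diagonal entries, and its diagonal cofactors are nonzero at the identity matrix. Moreover, $1-M[e,e]\Gamma[e,e]=\det M_e/\det M$, where $M_e$ arises by setting $M[e,e]$ to zero. The polynomial $\det M_e$ equals $-1$ if we start from the identity and put a $1$ on one edge of $G'$ at $e$.

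For (G2), take a linkage and shorten its paths so that each meets $T$ only in its first vertex. Put $1$ on the edges of the paths and on the diagonal entries of all vertices outside the paths, and $0$ elsewhere. For a path $p_0\dots p_\ell$, the rows $p_1,\dots,p_\ell$ and columns $p_0,\dots,p_{\ell-1}$ form a triangular block with unit diagonal. Every other row has a single $1$, in its own column. So some maximal minor is a nonzero polynomial.

As $|V'|\le n^2$, there are at most $3^{n^2}+3n^2+1$ polynomials, each of degree at most $n^2$. The claim follows from the Schwartz--Zippel lemma and a union bound.
\end{proof}

For now let $M$ be generic. We view vectors in $\Q^T$ as vectors in $\Q^{V'}$ that vanish outside $T$.

\begin{lemma}\label{lem:solve}
Let $(S,A_1,\dots,A_s)$ be a tight split of $G'$, and let $r\in\Q^{V'}$ vanish outside $S$. For every $i$ there are $y_i\in\Q^T$ and $h_i\in\Q^{V'}$ such that $h_i$ vanishes on $S\cup A_i$ and $Mh_i=y_i+r$.
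\end{lemma}

\begin{proof}
By (G2) there is an $h_i$ vanishing on $S\cup A_i$ such that $Mh_i$ and $r$ agree outside $A_i\cup T$. Both are zero on $A_i$, since all neighbors of $A_i$ lie in $S\cup A_i$. Hence $y_i=Mh_i-r$ vanishes outside $T$.
\end{proof}

\subparagraph{Applying representative sets.}
For $f\in E$ let $u_f\in\Q^T$ be row $f$ of $\Gamma$, restricted to the columns $T$. For $e\in E$ put
\[
\alpha_e=\frac{-1}{\Gamma[e,e]},\qquad\beta_e=\frac{M[e,e]}{1-M[e,e]\Gamma[e,e]}.
\]
By (G1) these numbers are defined and nonzero. They are distinct, since equality would give $M[e,e]\Gamma[e,e]-1=M[e,e]\Gamma[e,e]$.

\begin{definition}
An edge $e\in E$ is \emph{deletable} if
\[
u_e^{\otimes s}\in\operatorname{span}\bigl\{(u_f+\alpha_e\Gamma[f,e]\,u_e)^{\otimes s}\mid f\in E\setminus\{e\}\bigr\}.
\]
It is \emph{contractible} if the same holds with $\beta_e$ in place of $\alpha_e$.
\end{definition}

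Both conditions can be tested in polynomial time by Gaussian elimination.

\begin{lemma}\label{lem:safe}
If $e$ is deletable, then no tight split of $G'$ has $e$ in its separator. If $e$ is contractible, then no tight split of $G'$ has both ends of $e$ in its separator.
\end{lemma}

\begin{proof}
Let $(S,A_1,\dots,A_s)$ be tight, and let $\mathbf 1_e$ be the unit vector at $e$.

Suppose first that $e\in S$. Apply Lemma~\ref{lem:solve} with $r=\mathbf 1_e$. From $h_i=\Gamma y_i+\Gamma\mathbf 1_e$ we get $h_i(f)=u_f\cdot y_i+\Gamma[f,e]$ for all $f\in E$. Since $h_i(e)=0$, we have $u_e\cdot y_i=-\Gamma[e,e]\neq0$, and therefore
\[
h_i(f)=(u_f+\alpha_e\Gamma[f,e]\,u_e)\cdot y_i\qquad\text{for }f\in E\setminus\{e\}.
\]
Every $f$ lies in some $S\cup A_i$, and for this $i$ we have $h_i(f)=0$. By the first item of Lemma~\ref{lem:rep}, the edge $e$ is not deletable.

Now suppose that both ends of $e$ are in $S$. The vector $r=M\mathbf 1_e-M[e,e]\mathbf 1_e$ is supported on these two ends, so Lemma~\ref{lem:solve} applies. Row $e$ of $Mh_i=y_i+r$ reads $M[e,e]h_i(e)=0$, so again $h_i(e)=0$. This time $h_i=\Gamma y_i+\mathbf 1_e-M[e,e]\Gamma\mathbf 1_e$. Evaluating at $e$ gives $u_e\cdot y_i=M[e,e]\Gamma[e,e]-1\ne0$. For $f\in E\setminus\{e\}$ it follows that
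\[
h_i(f)=u_f\cdot y_i-M[e,e]\Gamma[f,e]=(u_f+\beta_e\Gamma[f,e]\,u_e)\cdot y_i.
\]
As before, Lemma~\ref{lem:rep} shows that $e$ is not contractible.
\end{proof}

The vectors in the two tests depend on $e$, so the usual dimension bound for representative sets does not limit the number of edges that fail them. The next proof removes this dependence by eliminating the term $\Gamma[f,e]$. It uses only (G1).

\begin{lemma}\label{lem:count}
At most $\binom{|T|+s^2-1}{s^2}$ edges are neither deletable nor contractible.
\end{lemma}

\begin{proof}
Let $e$ be such an edge. By the second item of Lemma~\ref{lem:rep} there are forms $\varphi,\psi$ of degree $s$, both nonzero at $u_e$, such that for all $f\in E\setminus\{e\}$
\[
\varphi(u_f+\alpha_e\Gamma[f,e]\,u_e)=0=\psi(u_f+\beta_e\Gamma[f,e]\,u_e).
\]
For $u\in\Q^T$ consider the two polynomials
\[
\lambda\mapsto\varphi(u+\alpha_e\lambda u_e)\qquad\text{and}\qquad\lambda\mapsto\psi(u+\beta_e\lambda u_e).
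\]
They have degree exactly $s$, with leading coefficients $\alpha_e^s\varphi(u_e)$ and $\beta_e^s\psi(u_e)$ that do not depend on $u$. Let $R_e(u)$ be their resultant. It is a polynomial in $u$, and it equals a nonzero constant times the product of the $s^2$ differences between a root of the first and a root of the second polynomial. Scaling $u$ scales all roots by the same factor, so $R_e$ is a form of degree $s^2$.

For $u=u_f$ with $f\ne e$, the polynomials have the common root $\Gamma[f,e]$, so $R_e(u_f)=0$. For $u=u_e$ they are $(1+\alpha_e\lambda)^s\varphi(u_e)$ and $(1+\beta_e\lambda)^s\psi(u_e)$. These have no common root because $\alpha_e\ne\beta_e$, so $R_e(u_e)\ne0$. The forms $R_e$ are thus linearly independent. The stated bound is the dimension of the space of forms of degree $s^2$ in $|T|$ variables.
\end{proof}

\subparagraph{Shrinking the input graph to $\boldsymbol{\Oh(|T|^{s^2})}$ edges.}
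It remains to apply the tests repeatedly.

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Let $n$ be the number of vertices of the input. As long as the current graph $G$ has more edges than allowed, draw a new matrix as in Lemma~\ref{lem:generic}. By Lemma~\ref{lem:count} some edge $e$ is deletable or contractible, and we delete or contract it accordingly. At the end we remove isolated non-terminals. There are at most $n^2$ rounds, so all matrices are generic with probability at least $1-2^{-n}$.

For a generic matrix no edge between two terminals $a,b$ is contractible, because the split $(\{a,b\},V'\setminus\{a,b\},\emptyset,\dots,\emptyset)$ is tight. If we observe that (G1) fails, or that such an edge is contractible, we draw again. So the terminals stay distinct.

We lift a split of $H$ through the rounds in reverse order, after adding the removed isolated vertices to $A_1$. Let $(X,A_1,\dots,A_s)$ be a split of the graph after a round, and let $G$ be the graph before it. If $e$ was contracted to a vertex of some $A_i$, we replace this vertex by the two ends of $e$ and have a dominating split of $G$.

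Otherwise we define a set $S$ of size $|X|+1$. If $e$ was deleted, let $S=X\cup\{e\}$. If $e$ was contracted to a vertex of $X$, let $S$ arise from $X$ by replacing this vertex by the two ends of $e$. Every $f\in E\setminus S$ has both ends in $S\cup A_i$ for some $i$, and we add $f$ to such an $A_i$. This gives a split of $G'$ with separator $S$. If the matrix of this round was generic, the split is not tight by Lemma~\ref{lem:safe}. Lemma~\ref{lem:replace} then yields a split of $G$ of order at most $|X|$, which dominates the given one. If the split is tight, we report failure.
\end{proof}

The case $s=2$ gives the sparsifiers asked for in~\cite{CC15}, with no loss in quality.

\begin{corollary}
In randomized polynomial time one can compute a minor $H$ of $G$ with $\Oh(|T|^4)$ vertices and edges such that, with high probability, for all $T_1,T_2\subseteq T$ the maximum number of disjoint $T_1$--$T_2$ paths is the same in $G$ and $H$.
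\end{corollary}

\begin{proof}
Disjoint paths in $H$ give disjoint paths in $G$. Conversely, a set meeting all $T_1$--$T_2$ paths in $H$ is the separator of a split with $T_1\cap A_2=T_2\cap A_1=\emptyset$. A dominating split of $G$ has the same property, and Menger's Theorem finishes the proof.
\end{proof}

\section{Reducing the size of the bags}\label{sec:bags}

We now have small minors that retain the separators of a given set. To obtain the Turing kernel, we take this set to be a largest bag and let $s=3$.

The following improvement step is due to Korhonen~\cite{Kor21}. He applies it to a minimum split, which we cannot compute. Local optimality suffices (cf.~\cite{KL23}), and we include the proof.

\begin{lemma}\label{lem:improve}
Let $W$ be a largest bag of a reduced tree decomposition of $G$. Let $(X,A_1,A_2,A_3)$ be a split of $G$ with $|X|+|W\cap A_i|<|W|$ for all $i$. In polynomial time we can compute a reduced tree decomposition of $G$ with no bag larger than $W$ and with fewer bags of size $|W|$.
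\end{lemma}

\begin{proof}
Root the tree at $W$. For a node $t$, let $D_t$ be the set of vertices that occur only in proper descendants of $t$. Then $D_t\cap W=\emptyset$, and all neighbors of $D_t$ lie in $D_t\cup B_t$. The \emph{depth} of a vertex is the depth of the highest node that contains it.

Suppose that for some $t$ and $i$ we have
\begin{equation}\label{eq:local}
X\cap D_t\ne\emptyset\quad\text{and}\quad|B_t\setminus(A_i\cup X)|\le|X\cap D_t|.
\end{equation}
Replace $A_i$ by $A_i\cup D_t$, each other $A_j$ by $A_j\setminus(D_t\cup B_t)$, and $X$ by $(X\setminus D_t)\cup(B_t\setminus(A_i\cup X))$. The result is a split that dominates the old one with respect to $W$. The vertices leaving the separator are deeper than $t$, while those entering it are not, and they are no more numerous. So the total depth of the separator decreases. After at most $|V|^2$ such changes, \eqref{eq:local} holds for no $t$ and $i$.

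For each $i$ take a copy of the tree with bags
\[
B_t^i=(B_t\cap(A_i\cup X))\cup(X\cap D_t).
\]
This is a tree decomposition of $G[A_i\cup X]$ with root bag $X\cup(W\cap A_i)$. Joining the three roots to a new node with bag $X$ gives a tree decomposition of $G$. These four bags are smaller than $W$.

If $X\cap D_t\ne\emptyset$, then $|B_t^i|<|B_t|$ because \eqref{eq:local} fails. Otherwise $B_t^i\subseteq B_t$, and equality for two values of $i$ implies $B_t\subseteq X$ and hence $|B_t|<|W|$. So every old bag of size $|W|$ gives rise to at most one new bag of that size, and the root gives rise to none. Making the decomposition reduced only removes bags.
\end{proof}

\begin{theorem}\label{thm:kernel}
Suppose that an oracle returns, for any graph $H$, a tree decomposition of width at most $c\cdot\tw(H)$. For a graph $G$ of treewidth $k$ we can then compute a tree decomposition of width at most $2ck+1$ in expected polynomial time. Every query is a minor of $G$ with $\Oh(k^9\log^{9/2}k)$ vertices and edges. The algorithm needs to know neither $c$ nor $k$.
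\end{theorem}

\begin{proof}
Start with a reduced decomposition of width $\Oh(k\sqrt{\log k})$, computed as in~\cite{FHL08}, and repeat the following round. Let $W$ be a largest bag. Compute a minor $H$ by Theorem~\ref{thm:minor} with $T=W$ and $s=3$. It has size $\Oh(|W|^9)$, as required. Query the oracle on $H$, and let $K$ be the largest bag size in its answer. Since $H$ is a minor of $G$, we have $K\le ck+1$.

If $|W|\le2K$, output the current decomposition. Its width is at most $2ck+1$.

Otherwise choose a bag $X$ of the answer such that each component of $H-X$ has at most $|W|/2$ terminals. Regard each component as a group. While there are at least four groups, merge two with the fewest terminals; together they have at most $|W|/2$. We obtain a split $(X,A_1,A_2,A_3)$ of $H$ with
\[
|X|+|W\cap A_i|\le K+|W|/2<|W|\qquad\text{for all }i.
\]
Lift it to a dominating split of $G$, which satisfies the same strict inequalities, and apply Lemma~\ref{lem:improve}. If the lifting fails, which has probability at most $1/2$, repeat the round.

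A reduced decomposition has at most $|V|$ bags, so there are at most $|V|^2$ successful rounds.
\end{proof}

If decompositions are measured by their largest bag, the proof gives a $2$-approximate Turing kernel. If they are measured by width, it gives a $(2+\varepsilon)$-approximate one for every fixed $\varepsilon>0$, because graphs with $k\le1/\varepsilon$ can be solved exactly~\cite{Bod96}.

\section{Hardness of exact Turing kernelization}\label{sec:hard}

In this section we show that the loss cannot be removed altogether, assuming the conjecture of~\cite{HKSWW15}. We reduce from the following problem.

\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
\FSAT\hfill\textbf{Parameter:} $n$\\
\textbf{Input:} A Boolean formula $\Phi$ of arbitrary length in $n$ variables.\\
\textbf{Question:} Is $\Phi$ satisfiable?
\end{minipage}}\end{center}

\begin{theorem}\label{thm:hard}
Given $\Phi$, one can compute in polynomial time a graph $G$ and an integer $K\in\Oh(n^6)$ with the following properties. If $\Phi$ is satisfiable, then $G$ has pathwidth less than $K$. If $G$ has treewidth less than $K$, then $\Phi$ is satisfiable. In particular, \TW and \PW are $\mathrm{WK}[t]$-hard for every $t\ge1$.
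\end{theorem}

The graph will contain a long \emph{clock} that every narrow decomposition has to traverse in order. Each literal has a large clique, its \emph{switch}, for which there is room only before or after a certain stretch of the clock. This choice stores one bit. A switch can be read only a few times, so we first copy the variables down the formula tree.

\subparagraph{Nested formulas.}
A \emph{nested formula} is a well-parenthesized word that consists of nonempty clauses and one pair of brackets for each variable. We require that every variable occurs in between one and six clauses, once in each, and that these clauses lie between its brackets. The \emph{depth} of a variable is the number of bracket pairs around it, including its own. The word is \emph{satisfiable} if the conjunction of its clauses is.

\begin{lemma}\label{lem:nested}
In polynomial time we can compute a nested formula of maximum depth $\Oh(n^2)$ that is satisfiable if and only if $\Phi$ is.
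\end{lemma}

\begin{proof}
If $\Phi$ has length at least $2^n$, or simplifies to a constant, we decide it directly and output a fixed instance. Otherwise we rebalance it~\cite{Spi71} into a formula of polynomial length and height $\Oh(n)$, with binary gates $\wedge,\vee$ and literals at the leaves.

For every node $w$ we introduce a variable $y_w$ and copies $x_{1,w},\dots,x_{n,w}$ of the variables of $\Phi$. The word for $w$ opens the brackets of these $n$ copies, and of $y_{w'}$ and $y_{w''}$ if $w$ has children $w',w''$. Unless $w$ is the root, it continues with two clauses for each $i$ which equate $x_{i,w}$ with the copy at the parent. Next come one or two clauses stating that $y_w$ implies $y_{w'}\wedge y_{w''}$, or $y_{w'}\vee y_{w''}$, or the copy of the literal at $w$, according to the type of $w$. Then follow the words for the children and the closing brackets.

We enclose the word of the root $w_0$, together with the clause $(y_{w_0})$, in the brackets of $y_{w_0}$, and discard unused variables. No variable occurs in more than six clauses, and each level of the tree adds at most $n+2$ to the depth. The clauses force all copies to agree and allow $y_w$ to be true only if node $w$ evaluates to true. Conversely, the true node values of a satisfying assignment satisfy all clauses.
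\end{proof}

Fix this nested formula, let $D$ be its maximum depth, and put
\[
F=12D,\qquad d_j=(D-j+1)(F+2),\qquad\kappa=d_1+F,\qquad\Lambda=2\sum_{j=1}^Dd_j.
\]
Let $L=\Lambda+\kappa+2$ and $K=L+\Lambda+\kappa+1$. Then $K<2L$ and $K\in\Oh(D^3)$.

We turn the word into a sequence of \emph{steps} $1,\dots,N$. A clause becomes one step. An opening bracket becomes a \emph{pause} followed by a \emph{check}, and a closing bracket becomes a check followed by a pause. A variable is \emph{active} from its first check to its second check, both included. Let $b(g)\le6D$ be the total number of occurrences, anywhere in the formula, of the variables active at step $g$. Define
\[
\capa(g)=\begin{cases}
d_j+F&\text{if $g$ is a pause of a variable of depth $j$,}\\
b(g)&\text{if $g$ is a check,}\\
b(g)+r-2&\text{if $g$ is a clause with $r$ literals.}
\end{cases}
\]
In the last case $1\le r\le b(g)$. Hence $0\le\capa(g)\le\kappa$ for all steps, and $\capa(g)\le F$ for checks and clauses. Since $d_{j+1}+F=d_j-2$ and $F\le d_j-2$, we also have
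\begin{equation}\label{eq:cap}
\capa(g)\le d_j-2\quad\text{whenever a variable of depth $j$ is active at $g$.}
\end{equation}

\subparagraph{The construction.}
The graph $G$ has four kinds of vertices.
\begin{description}
\item[Clock.] There are disjoint cliques $C_0,\dots,C_N$ of size $L$, with a perfect matching between $C_{g-1}$ and $C_g$ for each step $g$. The matchings form $L$ disjoint paths, the \emph{lanes} of the clock.

\item[Bundles.] For each depth $j$ there are two bundles, one for the positive and one for the negative literals of the variables of depth $j$. A bundle with literals $\ell_1,\dots,\ell_p$, in the order of their brackets, consists of disjoint sets $P_0,\dots,P_p$ of size $d_j$. The set $P_{i-1}\cup P_i$ is a clique, called the \emph{switch} of $\ell_i$. We fix $d_j$ disjoint paths through $P_0,\dots,P_p$, each with one vertex in every set, as the lanes of the bundle. We make $C_0$ together with the first sets of all bundles a clique, and likewise $C_N$ together with the last sets.

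\item[Probes.] For each occurrence of a literal $\ell$ in a clause step $g$ there are two vertices. One is a probe of $\ell$ and is \emph{attached} to $C_{g-1}$. The other is a probe of $\neg\ell$ and is attached to $C_g$. A probe is adjacent to the whole clique to which it is attached. The switch of a literal and all its probes together form a clique.

\item[Fillers.] For each $i\in\{1,\dots,\kappa\}$ and each maximal interval $[g,g']$ of steps on which $\kappa-\capa\ge i$, there is a vertex adjacent to all of $C_{g-1}\cup C_{g'}$. It \emph{spans} the steps of this interval.
\end{description}
There are $L+\Lambda$ lanes in total. Exactly $\kappa-\capa(g)$ fillers span step $g$, and $\kappa-\max\{\capa(g),\capa(g+1)\}$ of them span both $g$ and $g+1$.

A \emph{schedule} declares every literal \emph{early} or \emph{late}. Consider a probe that is attached to $C_a$ and a step $g$ at which its variable is active. The probe \emph{covers} $g$ if its literal is early and $g\le a$, or if its literal is late and $g>a$. A schedule is \emph{feasible} if every check or clause step $g$ is covered by at most $\capa(g)$ probes.

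\begin{lemma}\label{lem:schedule}
The nested formula is satisfiable if and only if there is a feasible schedule.
\end{lemma}

\begin{proof}
Call a variable \emph{consistent} if exactly one of its literals is early, and regard this literal as true. Consider an occurrence of a consistent variable in a clause step $g$. Its two probes together cover every active step other than $g$ exactly once. They cover $g$ twice if the occurring literal is false, and not at all if it is true.

If all variables are consistent, every check $g$ is therefore covered $b(g)$ times. A clause step $g$ with $r$ literals, of which $q$ are true, is covered $b(g)+r-2q$ times. Such a schedule is feasible exactly if all clauses are satisfied.

Otherwise take an inconsistent variable of least depth. All other variables that are active at its checks are consistent. If both its literals are early, all its probes cover its first check. If both are late, they all cover its second check. It has two probes per occurrence, so in either case some check $g$ is covered more than $b(g)$ times, and the schedule is not feasible.
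\end{proof}

\subparagraph{The reduction is correct.}
We show that narrow decompositions correspond to feasible schedules.

\begin{lemma}\label{lem:complete}
If there is a feasible schedule, then $G$ has a path decomposition with bags of size at most $K$.
\end{lemma}

\begin{proof}
By the preceding proof all variables are consistent. We \emph{throw} the switch of an early literal in the first pause of its variable, and the switch of a late literal in the second. So one switch is thrown in each pause, and the switches of a bundle are thrown in order.

Let $Z_g$ consist of the fillers that span $g$, the probes that cover $g$, and the probes of the literal whose switch is thrown in $g$. Each filler or probe is in $Z_g$ for an interval of steps. For a pause $g$, the probes in $Z_g$ belong to at most $D$ variables, so there are at most $F$ of them. By feasibility, $|Z_g|\le\kappa$ holds for every step. For a pause of depth $j$ we even have $|Z_g|\le\kappa-d_j$.

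We keep a current set in each bundle, initially the first one. For step $g$ we create $L$ bags, all of which contain $Z_g$ and the current sets. In them we move from $C_{g-1}$ to $C_g$ one lane at a time, using $L+1$ clock vertices per bag. The first of these bags contains $C_{g-1}$ and the last contains $C_g$. Their size is at most $L+1+\Lambda+\kappa=K$.

If $g$ is a pause of depth $j$, we append one more bag. It consists of $C_g$, $Z_g$, the current sets, and the next set of the bundle whose switch is thrown. This set then becomes current. The bag has size at most $L+\Lambda+d_j+(\kappa-d_j)<K$, and it contains the switch with all its probes.

Every vertex occurs in consecutive bags. A probe attached to $C_a$ meets $C_a$ in step $a$ if it is early, and in step $a+1$ if it is late. A filler meets its two cliques in the first and the last step that it spans. The two end cliques lie in the first and the last bag. Thus all edges are covered.
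\end{proof}

\begin{lemma}\label{lem:sound}
If $G$ has a tree decomposition with bags of size at most $K$, then there is a feasible schedule.
\end{lemma}

\begin{proof}
We may assume that the decomposition is reduced, so that all adhesions have size at most $K-1$. Let $\nu_0$ and $\nu_1$ be nodes containing the end cliques around $C_0$ and $C_N$, respectively, and let $\pi$ be the path from $\nu_0$ to $\nu_1$. Every bag and adhesion on $\pi$ meets all $L+\Lambda$ lanes. The \emph{projection} of a node is the node of $\pi$ closest to it.

\begin{claim}
If $a<a'$ and the nodes $\mu$ and $\mu'$ contain $C_a$ and $C_{a'}$, respectively, then the projection of $\mu$ strictly precedes that of $\mu'$.
\end{claim}

\begin{proof}
Otherwise the projection of $\mu$ lies on the path from $\nu_0$ to $\mu$ and also on the path from $\mu'$ to $\nu_1$. Its bag then meets each lane of the clock once in $C_0\cup\dots\cup C_a$ and once in $C_{a'}\cup\dots\cup C_N$. This is impossible because $2L>K$.
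\end{proof}

For every step $g$ we can therefore choose an edge $\epsilon_g$ of $\pi$ such that all nodes containing a clique $C_a$ project before $\epsilon_g$ if $a<g$, and after $\epsilon_g$ if $a\ge g$. The edges $\epsilon_1,\dots,\epsilon_N$ are distinct and appear in this order. A vertex belongs to the adhesion of $\epsilon_g$ if it occurs in two nodes that project to different sides of $\epsilon_g$. A filler forms a clique with each of its two clock cliques, so it lies in the adhesion of $\epsilon_g$ for all steps $g$ that it spans.

For a literal $\ell$ of depth $j$, choose a node containing its switch $P_{i-1}\cup P_i$ and all its probes. Let $\mu_\ell$ be the projection of this node. The bag of $\mu_\ell$ meets each lane of the bundle twice, once in $P_0\cup\dots\cup P_{i-1}$ and once in $P_i\cup\dots\cup P_p$.

Suppose that $\mu_\ell$ lies between $\epsilon_g$ and $\epsilon_{g+1}$, where the variable of $\ell$ is active at both $g$ and $g+1$. Then its bag also contains all fillers spanning both steps. By \eqref{eq:cap} its size is at least
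\[
L+\Lambda+d_j+\kappa-(d_j-2)=K+1,
\]
a contradiction. So $\mu_\ell$ lies before the edge of the first check of the variable, or after the edge of its second check. We call $\ell$ early in the first case and late in the second.

Let a probe of $\ell$ be attached to $C_a$ and cover step $g$. It occurs in a node projecting to $\mu_\ell$ and in a node containing $C_a$. By the definition of covering, these nodes project to different sides of $\epsilon_g$. Hence the adhesion of $\epsilon_g$ contains all probes that cover $g$, in addition to $L+\Lambda$ lane vertices and $\kappa-\capa(g)$ fillers. Its size is at most $K-1=L+\Lambda+\kappa$, so at most $\capa(g)$ probes cover $g$.
\end{proof}

The graph $G$ has size polynomial in $N$ and $D$, and $K\in\Oh(D^3)\subseteq\Oh(n^6)$. Theorem~\ref{thm:hard} now follows from Lemmas~\ref{lem:nested}--\ref{lem:sound}, since treewidth is at most pathwidth.

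\section{Conclusions}

We have given a randomized polynomial Turing kernel for \TW with a constant approximation ratio, which answers the Turing version of the question of Lokshtanov et al.~\cite{LPRS17}. We have also shown that an exact one would give polynomial Turing kernels for the entire hierarchy of~\cite{HKSWW15}. We do not know whether every ratio $1+\varepsilon$ can be achieved, and our results do not settle whether there is an approximate kernel with a single query. Randomness enters our construction only through the matrix $M$. It would be interesting to see whether the recent deterministic methods of Koana and Kumabe~\cite{KK26} extend to our two tests.

The exponent $s^2$ in Theorem~\ref{thm:minor} is the degree of a resultant, and we have no reason to believe that it is optimal. For cuts with an unbounded number of parts, Eiben, Sharma, and Wahlstr\"om~\cite{ESW26} obtain mimicking networks of quasi-polynomial size. One may ask how small such networks can be if they are required to be minors.

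\begin{thebibliography}{99}\small
\bibitem{Bod96} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{BDFH09} H.~L. Bodlaender, R.~G. Downey, M.~R. Fellows, and D.~Hermelin. On problems without polynomial kernels. \emph{J. Comput. Syst. Sci.} 75, 2009.
\bibitem{CC15} C.~Chekuri and J.~Chuzhoy. Degree-3 treewidth sparsifiers. \emph{SODA}, 2015. arXiv:1410.1016.
\bibitem{CW14} R.~Chen and G.~Whittle. Intertwining connectivity in matroids. \emph{SIAM J. Discrete Math.} 28, 2014.
\bibitem{Dru15} A.~Drucker. New limits to classical and quantum instance compression. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{ESW26} E.~Eiben, R.~Sharma, and M.~Wahlstr\"om. Quasi-polynomial-sized vertex multicut-mimicking networks and kernelization for Vertex Multiway Cut. arXiv:2611.07880, 2026.
\bibitem{FHL08} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38, 2008.
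\bibitem{HKSWW15} D.~Hermelin, S.~Kratsch, K.~So{\l}tys, M.~Wahlstr\"om, and X.~Wu. A completeness theory for polynomial (Turing) kernelization. \emph{Algorithmica} 71, 2015.
\bibitem{HK18} E.-M.~C. Hols and S.~Kratsch. A randomized polynomial kernel for Subset Feedback Vertex Set. \emph{Theory Comput. Syst.} 62, 2018. arXiv:1512.02510.
\bibitem{HKP20} E.-M.~C. Hols, S.~Kratsch, and A.~Pieterse. Approximate Turing kernelization for problems parameterized by treewidth. \emph{ESA}, 2020.
\bibitem{IP73} A.~W. Ingleton and M.~J. Piff. Gammoids and transversal matroids. \emph{J. Combin. Theory Ser. B} 15, 1973.
\bibitem{KK26} T.~Koana and S.~Kumabe. A deterministic polynomial kernel for Odd Cycle Transversal. arXiv:2609.29141, 2026.
\bibitem{Kor21} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. \emph{FOCS}, 2021.
\bibitem{KL23} T.~Korhonen and D.~Lokshtanov. An improved parameterized algorithm for treewidth. \emph{STOC}, 2023.
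\bibitem{KW20} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: New tools for kernelization. \emph{J. ACM} 67, 2020.
\bibitem{LPRS17} D.~Lokshtanov, F.~Panolan, M.~S. Ramanujan, and S.~Saurabh. Lossy kernelization. \emph{STOC}, 2017. Full version: arXiv:1604.04111.
\bibitem{Lov77} L.~Lov\'asz. Flats in matroids and geometric graphs. \emph{Proc. Sixth British Combinatorial Conference}, 1977.
\bibitem{Mar09} D.~Marx. A parameterized view on matroid optimization problems. \emph{Theor. Comput. Sci.} 410, 2009.
\bibitem{Spi71} P.~M. Spira. On time-hardware complexity tradeoffs for Boolean functions. \emph{Proc. 4th Hawaii Symposium on System Sciences}, 1971.
\bibitem{STD10} S.~Sullivant, K.~Talaska, and J.~Draisma. Trek separation for Gaussian graphical models. \emph{Ann. Statist.} 38, 2010.
\bibitem{WAPL14} Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu. Inapproximability of treewidth and related problems. \emph{J. Artif. Intell. Res.} 49, 2014.
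\end{thebibliography}

\end{document}
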